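\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[round]{natbib}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\convd}{\xrightarrow{\,d\,}}
\newcommand{\tind}{t_{\mathrm{ind}}}
\newcommand{\emb}{\mathrm{emb}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\mC}{\mathsf{C}}
\newcommand{\mF}{\mathsf{F}}
\newcommand{\mG}{\mathsf{G}}
\newcommand{\mS}{\mathsf{S}}
\newcommand{\mT}{\mathsf{T}}
\newcommand{\mU}{\mathsf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
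\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Cliques in the graphon limit of random cographs]{Cliques and independent sets in the graphon limit of random cographs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that uniform labelled and unlabelled cographs with $n$ vertices converge to the Brownian graphon jointly with their clique and independence numbers, rescaled by $n^{0.8152\ldots}$. Together with its analogue for separable permutations, this proves a conjecture of Adhikari, Borga, Budzinski, Da Silva and S\'enizergues. The result extends to all subcritical classes with prescribed primes. We also determine the law of the limit up to a scale factor.
\end{abstract}

\maketitle

\section{Introduction}

A cograph is a graph that can be assembled from single vertices by disjoint unions and joins. Let $\mG_n$ and $\mU_n$ denote the uniform labelled and the uniform unlabelled cograph with $n$ vertices. \citet{St} and \citet{BBcog} showed that both converge in distribution to a random graphon $W_{1/2}$, a member of the family $(W_p)_{0<p<1}$ of Brownian graphons.\footnote{The first arXiv version of \citet{St} speaks of convergence in probability. The limit is random, and the correct mode is convergence in distribution.}

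Graphon convergence does not register changes to $o(n)$ vertices. It therefore says little about the clique number $\omega(G)$ or the independence number $\omega(\overline G)$, where $\overline{G}$ denotes the complement. For uniform cographs, \citet{BBind} proved that these are $o(n)$ in probability, and to our knowledge this is the best upper bound so far. Much more is known for graphs that are sampled from the limit $W_p$ itself. Let $\gamma=\gamma(p)\in(1/2,1)$ and $\alpha=\alpha(p)$ be defined by
\begin{align}\label{eq:gamma}
\frac{\Gamma(1-\gamma)^2}{\Gamma(1-2\gamma)}=\frac{p-1}{p},\qquad \alpha=\frac1{2\gamma}.
\end{align}
Improving on power-law bounds of \citet{BDG}, \citet{ABBDS} showed that the clique and independence numbers of such a sample, divided by $n^{\alpha(p)}$ and $n^{\alpha(1-p)}$, converge to positive random variables $X_p$ and $\overline X_p$ that are functions of $W_p$. These samples are not uniform cographs. Our main result adds both statistics to the graphon limit of the uniform models.

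\begin{theorem}\label{te:main}
Let $\alpha=\alpha(1/2)\approx0.815226$. There is a constant $c>0$ such that
\[
\left(\mG_n,\ \frac{\omega(\mG_n)}{n^{\alpha}},\ \frac{\omega(\overline{\mG}_n)}{n^{\alpha}}\right)\convd\left(W_{1/2},\ cX_{1/2},\ c\overline X_{1/2}\right),
\]
and all moments of the last two coordinates converge. The same holds, each with its own constant, for $\mU_n$ and for the graph of a uniform separable permutation of size $n$.
\end{theorem}

The graph of a permutation $\pi$ joins $i<j$ when $\pi(i)<\pi(j)$. Its cliques and independent sets are the increasing and decreasing subsequences. Theorem~\ref{te:main} proves \citet[Conj.~1.4]{ABBDS}, and with it the weaker \citet[Conj.~1.6]{BDG} on the exponent. The former conjecture uses one letter $c$ for cographs and for permutations. We obtain a constant for each model, and we do not claim that these constants agree.

The recent survey by \citet[Problem~19]{BFW} lists the permutation case as open, and asks about other classes with a Brownian limit as well. We treat all subcritical classes with prescribed primes. They are defined in Section~\ref{sec:classes}, and include every such class with finitely many primes.

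\begin{theorem}\label{te:classes}
Let $\mC_n$ be the uniform member of size $n$ of a subcritical class of labelled graphs, unlabelled graphs or permutations. There are constants $0<p<1$ and $c,\bar c>0$ such that
\[
\left(\mC_n,\ \frac{\omega(\mC_n)}{n^{\alpha(p)}},\ \frac{\omega(\overline{\mC}_n)}{n^{\alpha(1-p)}}\right)\convd\left(W_p,\ cX_p,\ \bar c\,\overline X_p\right),
\]
and all moments of the last two coordinates converge.
\end{theorem}

Convergence of the first coordinate is due to \citet{Len} for labelled graphs, and follows from \citet{BBuniv} for permutations. For unlabelled graphs other than cographs it appears to be new.

\citet{ABBDS} also ask for the law of $X_p$, and whether different parameters give different laws. For $s>0$ and integers $i,j,k\ge1$ we set
\begin{align}\label{eq:kappa}
s_k=(2k-1)\gamma,\quad \kappa(s)=p\frac{\Gamma(1+s)\Gamma(1-\gamma)}{\Gamma(1+s-\gamma)}+1-p,\quad \beta_{i,j}=\frac{\Gamma(1+s_i)\Gamma(1+s_j)}{\Gamma(1+s_i+s_j)}.
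\end{align}
We define $a_1=1/\kappa(\gamma)$ and, for $k\ge2$,
\begin{align}\label{eq:ak}
a_k=\frac1{2\kappa(s_k)}\sum_{i+j=k}(p\beta_{i,j}+1-p)\,a_ia_j .
\end{align}

\begin{theorem}\label{te:law}
For each $0<p<1$ there is a constant $\lambda_p>0$ such that
\[
\E\big[(X_p/\lambda_p)^{-s_k}\big]=\sqrt{\pi/2}\,(2k-1)\,k!\,a_k,\qquad k\ge1.
\]
These moments determine the law of $X_p/\lambda_p$. Moreover, $-\log\P(X_p\le\epsilon)\asymp\epsilon^{-1/\alpha(p)}$ as $\epsilon\to0$. In particular, the laws of the $X_p$ are pairwise distinct, even up to scaling.
\end{theorem}

We have no closed form for $\lambda_p$, $c$ or $\bar c$. Proposition~\ref{pro:limit} expresses them through certain tail constants.

All our models reduce to a random graph that is built by substitution along a critical Galton--Watson tree. For unlabelled graphs this uses the branching processes in P\'olya structures of \citet{PS}, in the same way as \citet{St}. The main step is to show that the clique number of the unconditioned graph has tail $c_*x^{-\gamma}(1+o(1))$. An unconditioned tree is also central to \citet{ABBDS}, who treat the binary case by other methods. We use a comparison principle with explicit barriers. Comparison arguments for recursive distributional equations appear in \citet{AC} and \citet{Mo}, and our way of removing oscillations is modelled on the regularity theory of nonlocal equations, see \citet{Si}.

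The tail then determines the expected number of copies of each graph on the event that the clique number is at most $x$. These are the moments of a measure that encodes size, graphon and clique number together, and they are the same for all models after rescaling. A coupling along a spine allows us to fix the size exactly. The theorem of \citet{ABBDS} enters only at the very end, to identify the common limit as $(W_p,X_p)$.

\section{Graphons and subgraph counts}

We refer to \citet{Lo} and \citet{DJ} for the facts in this section. Graphs are finite and simple, and $|G|$ denotes the number of vertices. Let $\cW$ be the compact metric space of graphons up to weak isomorphism. We identify a graph with its step function in $\cW$.

For $W\in\cW$ let $G(k,W)$ be the random graph on $[k]=\{1,\dots,k\}$ sampled from $W$. Almost surely $G(k,W)\to W$ as $k\to\infty$. For a graph $H$ on $[k]$ we put $\tind(H,W)=\P(G(k,W)=H)$. The functions $\tind(H,\cdot)$ are continuous and separate points, and their linear span is an algebra containing the constants. Hence this span is dense in the space of continuous functions on $\cW$.

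Let $\emb(H,G)$ count the injective maps from $[k]$ to the vertex set of $G$ that preserve adjacency and non-adjacency. Then
\begin{align}\label{eq:emb}
\tind(H,G)=\frac{\emb(H,G)}{|G|^k}+O(1/|G|),\qquad \emb(H,G)\prod_{i=0}^{j-1}(|G|-k-i)=\sum_{H'}\emb(H',G),
\end{align}
where $H'$ ranges over the graphs on $[k+j]$ that induce $H$ on $[k]$.

\section{Classes with prescribed primes}\label{sec:classes}

To \emph{substitute} a graph $G'$ into a vertex $v$ of $G$ is to replace $v$ by $G'$ and to join all vertices of $G'$ to the former neighbours of $v$. A graph with at least four vertices is \emph{prime} if it does not arise in this way from two smaller graphs. By \citet{Ga}, each graph with at least two vertices is in a unique way a disjoint union of at least two connected graphs, a join of at least two graphs with connected complement, or a prime graph with a graph substituted into each vertex. Iterating this yields the modular decomposition.

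Given a set $\cP$ of prime graphs that is closed under isomorphism, let $\cC$ be the class of graphs whose decomposition uses only primes from $\cP$. Cographs correspond to $\cP=\emptyset$. Let $\cN^+$ consist of the connected members of $\cC$, and $\cN^-$ of those with connected complement. Let $\cR^+$ consist of the complete graphs with at least two vertices, and of the graphs obtained by substituting non-empty complete graphs into the vertices of a member of $\cP$. Define $\cR^-$ likewise with edgeless graphs. Gallai's theorem yields the isomorphisms of species
\begin{align}\label{eq:spec}
\cN^\pm\simeq\mathcal X+\cR^\pm\circ\cN^\mp,\qquad \cR^+\simeq\cR^-\simeq\cR:=\mathrm{SET}_{\ge2}+\cP\circ\mathrm{SET}_{\ge1},
\end{align}
with $\mathcal X$ denoting a single vertex.

Permutations admit the same decomposition, see \citet{AA}. Direct sums, skew sums and inflations act on their graphs as joins, disjoint unions and substitutions. Here $\cP$ is a set of simple permutations of size at least four, and $\cN^+$ and $\cN^-$ consist of the skew-indecomposable and the sum-indecomposable members of $\cC$. Equation~\eqref{eq:spec} holds with sequences in place of sets. Separable permutations correspond to $\cP=\emptyset$, and every substitution-closed class containing $12$ and $21$ corresponds to some $\cP$.

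In each setting $\cN^+$ and $\cN^-$ have the same generating series $\cN(z)$, which is exponential for labelled graphs and ordinary otherwise. It satisfies $\cN(z)=E(z,\cN(z))$ for
\[
E(z,y)=z+\begin{cases}e^y-1-y+\cP(e^y-1)&\text{for labelled graphs,}\\ Z_\cR(y,\cN(z^2),\cN(z^3),\dots)&\text{for unlabelled graphs,}\\ y^2/(1-y)+\cP(y/(1-y))&\text{for permutations,}\end{cases}
\]
where $Z_\cR$ is the cycle index sum. Let $\rho$ be the radius of convergence of $\cN(z)$. Since $\cN(z)\ge\cN(z)^2/2$ for $0\le z<\rho$, we have $\cN(\rho)<\infty$. In the unlabelled case this forces $\rho<1$, because $\cN^+$ contains all complete graphs.

\begin{definition}
The class $\cC$ is \emph{subcritical} if $\rho>0$ and $E(\rho+\epsilon,\cN(\rho)+\epsilon)<\infty$ for some $\epsilon>0$.
\end{definition}

For labelled graphs this is Condition~(C) of \citet{Len}. For permutations it is the standard case of \citet{BBuniv}. It always holds when $\cP$ is finite. Indeed, there are then only exponentially many decomposition trees, so $\rho>0$. For graphs, $E(z,y)$ is finite for all $y$ when $z$ is close to $\rho$; in the unlabelled case this uses $\rho^2<\rho$. For permutations, $\cN\ge\cN^2/(1-\cN)$ gives $\cN(\rho)\le1/2$.

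Subcritical classes satisfy
\begin{align}\label{eq:crit}
E_y(\rho,\cN(\rho))=1.
\end{align}
To see this, note that $\cN'=E_z+E_y\cN'$ gives $E_y(z,\cN(z))<1$ for $0<z<\rho$. If the inequality were strict at $\rho$, the implicit function theorem would contradict Pringsheim's theorem.

\section{The limit object}\label{sec:limit}

Take a uniform plane binary tree with $k$ labelled leaves. Mark its internal vertices independently with $\oplus$ or $\ominus$, where $\oplus$ has probability $p$. Join two leaves if their lowest common ancestor is marked $\oplus$. The Brownian graphon $W_p$ is the random graphon for which $G(k,W_p)$ has the law of this graph for all $k$. Note that $1-W_p$ is distributed like $W_{1-p}$.

\begin{theorem}[{\citealp[Thm.~1.3]{ABBDS}}]\label{te:abbds}
For each $0<p<1$ there is a measurable function $x_p$ on $\cW$ such that $X_p:=x_p(W_p)$ is almost surely positive and finite, and $\omega(G(n,W_p))/n^{\alpha(p)}\to X_p$ almost surely.
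\end{theorem}

Their equation for $\alpha(p)$ becomes \eqref{eq:gamma} by the duplication formula for $\Gamma$. We set $\overline X_p=x_{1-p}(1-W_p)$.

The joint law of $W_p$ and $X_p$ will be described by numbers $v_H$ indexed by graphs. If $|H|=1$ we set $v_H=1/\kappa(\gamma)$. If $|H|=k\ge2$ we set
\begin{align}\label{eq:vH}
v_H=\frac1{\kappa(s_k)}\sum_{\{I,I'\}}\chi_H(I,I')\,v_{H[I]}\,v_{H[I']}.
\end{align}
The sum ranges over the unordered partitions of the vertex set into two non-empty parts. The factor $\chi_H(I,I')$ equals $p\beta_{|I|,|I'|}$ if all edges between $I$ and $I'$ are present, $1-p$ if none is present, and $0$ otherwise. Summing \eqref{eq:vH} over the graphs $H$ on $[k]$ and comparing with \eqref{eq:ak} shows that $\sum_Hv_H=k!\,a_k$. We have $\beta_{i,j}\le1$ and
\begin{align}\label{eq:kappaint}
\kappa(s)=\int_0^1\big(p(1-t)^{-\gamma}+1-p\big)st^{s-1}\dd t\ge1.
\end{align}
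Hence
\begin{align}\label{eq:akbound}
a_k\le[z^k]\big(1-\sqrt{1-2z}\big)\le2^k.
\end{align}

\section{Random substitution graphs}\label{sec:model}

\subsection{The model}

A \emph{frame} is a non-empty graph whose vertices are coloured blue or green. Let $\mF$ be a random frame with $\xi$ blue vertices, numbered from $1$ to $\xi$, and $\zeta$ green vertices. Let $\eta$ count the edges with two blue ends. We assume that for some $\epsilon>0$
\begin{align}\label{eq:ass}
\E[\xi]=1,\qquad\E[e^{\epsilon(\xi+\zeta)}]<\infty,\qquad b:=\E\Big[\binom\xi2\Big]>0,\qquad p:=\frac{\E[\eta]}{b}\in(0,1).
\end{align}
From now on $\gamma$ and $\alpha$ refer to this value of $p$.

Start with $\mF$ and keep substituting independent copies of $\mF$ into the blue vertices. The frames form a critical Galton--Watson tree, so the process almost surely ends with a finite green graph $\mS$. Thus $\mS$ arises by substituting independent copies $\mS^1,\dots,\mS^\xi$ of $\mS$ into $\mF$. We write $L=\omega(\mS)$ and $L_i=\omega(\mS^i)$. We also assume
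\begin{align}\label{eq:aper}
q_n:=\P(|\mS|=n)>0\quad\text{for all large }n,
\end{align}
and let $\mS_n$ denote $\mS$ conditioned on having $n$ vertices.

\begin{theorem}\label{te:general}
Under \eqref{eq:ass} and \eqref{eq:aper}, the conclusion of Theorem~\ref{te:classes} holds for $\mS_n$, with $p$ given by \eqref{eq:ass}.
\end{theorem}

The proof is completed in Section~\ref{sec:cond}. Implicit constants may depend on the law of $\mF$.

\subsection{The spine decomposition}

We use the decomposition along a marked vertex, as in \citet{Al} and \citet{St}.

A \emph{segment} is generated as follows. Draw a frame with a marked blue vertex from the probability measure $\E[\sum_{i\le\xi}\delta_{(\mF,i)}]$. Then substitute independent copies of $\mS$ into the unmarked blue vertices. Let $J$ be the number of unmarked vertices of the result, and $B$ the clique number of the graph they induce. Let $A\le B$ be the clique number of the neighbourhood of the marked vertex. Substituting a graph with clique number $y$ into the marked vertex produces the clique number
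\begin{align}\label{eq:step}
\max(y+A,B).
\end{align}

A \emph{tip} is generated in the same way from a frame with a marked green vertex, drawn from $\E[\sum_{v\text{ green}}\delta_{(\mF,v)}]/\E[\zeta]$. Let $\mT_0$ be a tip, with $J_0$ vertices and clique number $B_0$. Take independent segments with parameters $(J_i,A_i,B_i)_{i\ge1}$, and let $\mT_\ell$ be the result of substituting $\mT_{\ell-1}$ into the marked vertex of the $\ell$th one. Then
\begin{align}\label{eq:spinebound}
|\mT_\ell|=J_0+\dots+J_\ell,\qquad\omega(\mT_\ell)\le B_0+\dots+B_\ell.
\end{align}
We keep track of the underlying trees of frames, so that each vertex has a depth. By the branching property, $\mS_n$ with a uniformly marked vertex has law
\begin{align}\label{eq:spine}
\frac{\E[\zeta]}{nq_n}\sum_{\ell\ge0}\P(\mT_\ell\in\cdot\,,\ |\mT_\ell|=n).
\end{align}

\subsection{Enumerative preliminaries}

Set $\Phi(y,z)=\E[y^\xi z^\zeta]$ and $\sigma^2=2b/\E[\zeta]$. The series $\cS(z)=\E[z^{|\mS|}]$ satisfies $\cS(z)=\Phi(\cS(z),z)$. By \eqref{eq:ass} and \eqref{eq:aper}, the smooth implicit-function theorem of \citet[Thm.~VII.3]{FS} applies at the point $(1,1)$. It gives $\cS(z)=1-\sqrt2\sigma^{-1}\sqrt{1-z}+O(1-z)$ in a $\Delta$-domain. Consequently,
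\begin{align}\label{eq:Theta}
\Theta(z):=\E[z^J]=\Phi_y(\cS(z),z)=1-2\sqrt2\,b\sigma^{-1}\sqrt{1-z}+O(1-z).
\end{align}
The transfer theorem yields
\begin{align}\label{eq:qn}
q_n\sim(2\pi\sigma^2)^{-1/2}n^{-3/2},\qquad\P(J=n)\sim2bq_n.
\end{align}
In particular, $z=1$ is the only solution of $\Theta(z)=1$ in the closed unit disc. A further transfer gives
\begin{align}\label{eq:un}
u_n:=\sum_{\ell\ge0}\P(J_1+\dots+J_\ell=n)=[z^n]\frac1{1-\Theta(z)}\sim\frac{nq_n}{\E[\zeta]}.
\end{align}

\section{The clique number of the unconditioned graph}

Let $Q(x)=\P(L>x)$. We first determine its asymptotic behaviour.

\begin{theorem}\label{te:tail}
There is a constant $0<c_*<\infty$ such that $Q(x)\sim c_*x^{-\gamma}$ as $x\to\infty$.
\end{theorem}

\subsection{A comparison principle}

For $y_1,\dots,y_\xi\ge0$ let $f(y_1,\dots,y_\xi)$ be the largest weight of a clique in $\mF$, where the $i$th blue vertex has weight $y_i$ and green vertices have weight $1$. The function $f$ is non-decreasing and at least $\max_iy_i$, and $L=f(L_1,\dots,L_\xi)$.

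A \emph{tail function} is a function $R(x)=\P(Y>x)$, $x\ge0$, for a random variable $0\le Y<\infty$. With copies $Y_i$ of $Y$ that are independent of each other and of $\mF$, we set
\[
\Delta_R(x)=\P(f(Y_1,\dots,Y_\xi)>x)-R(x).
\]
Thus $\Delta_Q=0$.

\begin{lemma}\label{le:comp}
Let $R$ be a tail function and $x_0\ge0$.
\begin{enumerate}
\item If $Q\ge R$ on $[0,x_0]$ and $\Delta_R>0$ on $[x_0,\infty)$, then $Q\ge R$ everywhere.
\item If $Q\le R$ on $[0,x_0]$ and $\Delta_R<0$ on $[x_0,\infty)$, then $Q\le R$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
We claim that tail functions with $R_1\ge R_2$ on $[0,x)$ and $R_1(x)\le R_2(x)$ satisfy $\Delta_{R_1}(x)\ge\Delta_{R_2}(x)$. Let $(Y_i,Y_i')$ be independent pairs with tails $R_1$ and $R_2$, each coupled through quantiles. Then $\min(Y_i,x)\ge\min(Y_i',x)$ and $\P(Y_i'>x\ge Y_i)=R_2(x)-R_1(x)$. Suppose that $f(Y_1',\dots,Y'_\xi)>x\ge f(Y_1,\dots,Y_\xi)$. Then all $Y_i$ are at most $x$, and by monotonicity some $Y_i'$ exceeds $x$. This has probability at most $\E[\xi](R_2(x)-R_1(x))$, and the claim follows from $\E[\xi]=1$.

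If (1) fails, let $x=\inf\{Q<R\}\ge x_0$. Then $Q\ge R$ on $[0,x)$, and $Q(x)\le R(x)$ by right-continuity. The claim gives $0=\Delta_Q(x)\ge\Delta_R(x)>0$, a contradiction. The proof of (2) is symmetric.
\end{proof}

\subsection{Evaluating barriers}

Let $g,h$ be locally Lipschitz functions on $(0,\infty)$ that tend to zero at infinity. For $0<a<1$ we put $\|g\|_a=\operatorname{ess\,sup}_yy^{1+a}|g'(y)|$. We define the symmetric bilinear form
\[
\cB(g,h)(x)=p\iint_{y,z\le x<y+z}g'(y)h'(z)\dd y\dd z-g(x)h(x).
\]
For $0<a,a'<1$ the function $y^{-1-a}z^{-1-a'}$ is integrable over $\{y,z\le1<y+z\}$. By scaling,
\begin{align}\label{eq:Bbound}
|\cB(g,h)(x)|\le C_{a,a'}\|g\|_a\|h\|_{a'}\,x^{-a-a'}.
\end{align}
Write $\phi_a(x)=x^{-a}$ and $\phi=\phi_\gamma$. Then
\begin{align}\label{eq:psi}
\cB(\phi,\phi_a)(x)=\psi(a)x^{-\gamma-a},\qquad\psi(a)=p\int_0^1\gamma y^{-1-\gamma}\big((1-y)^{-a}-1\big)\dd y-1.
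\end{align}
The function $\psi$ is strictly increasing. For $a=\gamma$ the integral equals $1-\Gamma(1-\gamma)^2/\Gamma(1-2\gamma)$, by analytic continuation of the beta integral. So \eqref{eq:gamma} says precisely that $\psi(\gamma)=0$, that is, $\cB(\phi,\phi)=0$.

\begin{lemma}\label{le:expand}
For each $C_0$, uniformly over $x\ge1$ and tail functions $R$ with $\|R\|_\gamma\le C_0$,
\[
\Delta_R(x)=b\,\cB(R,R)(x)+O(x^{-1-\gamma}).
\]
\end{lemma}

\begin{proof}
We have $R(y)=O(y^{-\gamma})$, and $Y$ falls into a given subinterval of $[y,\infty)$ of length $t$ with probability at most $C_0y^{-1-\gamma}t$. As $1/2<\gamma<1$, we also have
\[
\E[\min(Y_1,Y_2)]=\int_0^\infty R^2=O(1),\qquad\E[\min(Y_1,x)]=O(x^{1-\gamma}),\qquad x^{-3\gamma}\le x^{-1-\gamma}.
\]
Let $\cE=\{\max_iY_i\le x<f(Y_1,\dots,Y_\xi)\}$ and $\cE_{ij}=\{Y_i,Y_j\le x<Y_i+Y_j\}$. Since $\P(\max_{i\le\xi}Y_i>x)=R(x)-bR(x)^2+O(R(x)^3)$, it suffices to prove
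\begin{align}\label{eq:goal}
\P(\cE)=pb\,\P(\cE_{12})+O(x^{-1-\gamma}).
\end{align}

\emph{Lower bound.} We have
\[
\P(\cE_{12})\le2\P\big(Y_1\ge x/2,\ x-\min(Y_2,x)<Y_1\le x\big)=O(x^{-2\gamma}).
\]
Distinguishing whether $Y_1\ge x/2$ gives
\[
\P(\cE_{12}\cap\cE_{13})\le\P\big(Y_1\ge x/2,\ x-\min(Y_2,Y_3)<Y_1\le x\big)+\P(\cE_{12})R(x/2)=O(x^{-1-\gamma}).
\]
The events $\cE_{12}\cap\cE_{34}$ and $\cE_{12}\cap\{Y_3>x\}$ have probability $O(x^{-3\gamma})$ by independence. Now $\cE$ occurs if $\max_iY_i\le x$ and $\cE_{ij}$ occurs for some edge $ij$ of $\mF$. Bonferroni's inequality yields $\P(\cE\mid\mF)\ge\eta\P(\cE_{12})-O(\xi^4x^{-1-\gamma})$.

\emph{Upper bound.} Suppose that $\cE$ occurs, that $\zeta\le x/2$, and that $\cE_{ij}$ occurs for no edge $ij$. Take a clique of weight greater than $x$. Its heaviest blue vertex $i$ satisfies $Y_i\ge x/(2\xi)$. If the clique has no other blue vertex, then $x-\zeta<Y_i\le x$. Otherwise let $j$ be the second heaviest. Then
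\[
x-Y_j-\zeta-\sum_{k\ne i,j}\min(Y_j,Y_k)<Y_i\le x-Y_j.
\]
In both cases $Y_i$ lies in an interval that, given $\mF$, is independent of $Y_i$ and has expected length $O(\xi+\zeta)$. A union bound over $i$ and $j$ shows that, on $\{\zeta\le x/2\}$,
\[
\P(\cE\mid\mF)\le\eta\P(\cE_{12})+O\big(\xi^4(\xi+\zeta)x^{-1-\gamma}\big).
\]
Taking expectations and using $\P(\zeta>x/2)=O(x^{-2})$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:tail}]
Fix $\gamma<\delta<\delta'<1$, so that $\psi(\delta)>0$. Let $m$ and $M$ be the limit inferior and the limit superior of $x^\gamma Q(x)$.

\emph{Step 1: $0<m\le M<\infty$.} Choose Lipschitz tail functions $R_\pm$ that equal $1$ on $[0,1]$ and $\phi\pm\phi_\delta$ for large arguments. Then $\|R_\pm-\phi\|_\delta$ and $\|R_\pm-\phi\mp\phi_\delta\|_{\delta'}$ are finite. Lemma~\ref{le:expand}, \eqref{eq:Bbound} and \eqref{eq:psi} give
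\[
\Delta_{R_\pm}(x)=\pm2b\psi(\delta)x^{-\gamma-\delta}+O(x^{-\gamma-\delta'}+x^{-2\delta}).
\]
Hence there is $x_1>1$ with $\pm\Delta_{R_\pm}>0$ on $[x_1,\infty)$. Green weights do not scale, so $f(ry)\ge rf(y)$ for $r\le1$ and $f(ry)\le rf(y)$ for $r\ge1$. It follows that on $[rx_1,\infty)$ we have $\Delta_{R_+(\cdot/r)}>0$ if $r\le1$, and $\Delta_{R_-(\cdot/r)}<0$ if $r\ge1$.

For $r<1/x_1$ we have $Q=1$ on $[0,rx_1]$, because $L\ge1$. Lemma~\ref{le:comp} gives $Q\ge R_+(\cdot/r)$ everywhere. For $r\ge1$ so large that $Q(r)\le R_-(x_1)$, we have $Q\le R_-(\cdot/r)$ on $[0,rx_1]$, and hence everywhere. This completes Step~1.

Now suppose that $m<M$. Fix $m<m'<M$ and $0<\theta<1$ with $m\theta^{-\gamma}<m'$. We will turn a single excess of $Q$ over $m\phi$ into a permanent one.

\emph{Step 2: a barrier with a bump.} Let $g_0\ne0$ be smooth, with values in $[0,1]$ and support in $(\theta,1)$. For $x\ge1$,
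\[
\cB(\phi,g_0)(x)=p\gamma\int_\theta^1g_0(z)(x-z)^{-1-\gamma}\dd z\ge p\gamma x^{-1-\gamma}\int g_0 .
\]
Let $g_1$ be smooth, equal to $0$ on $(0,1]$ and to $\phi+\phi_\delta$ on $[2,\infty)$. Then $\|g_1-\phi-\phi_\delta\|_{\delta'}<\infty$, so
\[
\cB(\phi,g_1)(x)=\psi(\delta)x^{-\gamma-\delta}+O(x^{-\gamma-\delta'}),\qquad x\ge1.
\]
Put $g=g_0+\tau g_1$ with $\tau>0$ small. The first display controls $\cB(\phi,g)$ on a bounded range, and the second controls it beyond that range. Thus $\inf_{x\ge1}x^{\gamma+\delta}\cB(\phi,g)(x)>0$. Moreover, $\|g\|_\gamma$ and $\|g-\tau\phi\|_\delta$ are finite, whence
\[
\cB(g,g)(x)=\cB(g-\tau\phi,g+\tau\phi)(x)=O(x^{-\gamma-\delta}).
\]
We may therefore fix $0<\epsilon<m'-m\theta^{-\gamma}$ and $c_1>0$ such that for all $m_0\in[m/2,m]$ the function $h=m_0\phi+\epsilon g$ is decreasing and satisfies
\begin{align}\label{eq:hsub}
\cB(h,h)(x)=2m_0\epsilon\cB(\phi,g)(x)+\epsilon^2\cB(g,g)(x)\ge c_1x^{-\gamma-\delta},\qquad x\ge1.
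\end{align}
We choose $m_0<m$ in this range with $m_0+\epsilon\tau>m$.

\emph{Step 3: comparison.} Pick $x_2>0$ with $Q\ge m_0\phi$ on $[x_2,\infty)$. There are arbitrarily large $r>x_2/\theta$ with $Q(r)\ge m'r^{-\gamma}$. For such $r$ set
\[
h_r(x)=r^{-\gamma}h(x/r),\qquad R(x)=h_r(\max(x,x_2)).
\]
On $[0,\theta r]$ we have $R(x)=m_0\phi(\max(x,x_2))\le Q(x)$. On $[\theta r,r]$ we have $R(x)\le(m\theta^{-\gamma}+\epsilon)r^{-\gamma}\le Q(r)\le Q(x)$. So $R$ is a tail function, and $R\le Q$ on $[0,r]$.

The function $R-h_r$ does not depend on $r$ and satisfies $\|R-h_r\|_\delta<\infty$. Also $\|R\|_\gamma\le\|h_r\|_\gamma=\|h\|_\gamma$. Write
\[
\cB(R,R)(x)=r^{-2\gamma}\cB(h,h)(x/r)+\cB(R-h_r,R+h_r)(x).
\]
By Lemma~\ref{le:expand}, \eqref{eq:Bbound} and \eqref{eq:hsub}, there is a constant $C$ independent of $r$ with
\[
\Delta_R(x)\ge(bc_1r^{\delta-\gamma}-C)\,x^{-\gamma-\delta},\qquad x\ge r.
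\]
For large $r$ this is positive, so Lemma~\ref{le:comp} gives $Q\ge R$ everywhere. But $x^\gamma R(x)\to m_0+\epsilon\tau>m$, contradicting the definition of $m$.
\end{proof}

\subsection{Subgraph counts under a bound on the clique number}

\begin{lemma}\label{le:segment}
The parameters of a segment satisfy $\P(B>x)=O(x^{-\gamma})$ and, for $0\le t<1$,
\[
\lim_{x\to\infty}x^\gamma\,\P\big(A>(1-t)x\text{ or }B>x\big)=2bc_*\big(p(1-t)^{-\gamma}+1-p\big).
\]
\end{lemma}

\begin{proof}
Condition on the marked frame. As $B\le\zeta+\sum_jL_j$, the conditional probability of $B>x$ is $O((\zeta+\xi^2)x^{-\gamma})$. This proves the first claim and, since $A\le B$, justifies dominated convergence in the second.

Suppose that the marked vertex has $d$ blue neighbours and $d'$ blue non-neighbours. Assign the threshold $(1-t)x$ to the former and $x$ to the latter. The event in question occurs if some $L_j$ exceeds its threshold. Conversely, let $\epsilon>0$ be small and $x\ge\zeta/\epsilon$. With probability $1-O(x^{-2\gamma})$, at most one $L_j$ exceeds $\epsilon x$. In that case the event forces some $L_j$ to exceed its threshold minus $(\xi+1)\epsilon x$. By Theorem~\ref{te:tail}, the conditional limit equals $c_*(d(1-t)^{-\gamma}+d')$. Finally, $\E[d]=2pb$ and $\E[d']=2(1-p)b$.
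\end{proof}

We define a positive linear operator on functions on $[0,\infty)$ by
\[
\cK F(x)=\E[F(x-A);\,B\le x].
\]

\begin{lemma}\label{le:green}
Let $s\ge\gamma$ and $w\ge0$. If $F\ge0$ is measurable and locally bounded, and $x^{\gamma-s}F(x)\to w$, then
\[
x^{-s}\sum_{\ell\ge0}\cK^\ell F(x)\to w':=\frac{w}{2bc_*\kappa(s)}.
\]
\end{lemma}

\begin{proof}
Let $V(x)=x^s$ and $\Psi=V-\cK V$. By Lemma~\ref{le:segment}, \eqref{eq:kappaint} and dominated convergence,
\[
\Psi(x)=x^s\int_0^1\P\big(A>(1-t)x\text{ or }B>x\big)st^{s-1}\dd t\sim2bc_*\kappa(s)x^{s-\gamma}.
\]
Since $\cK^\ell V(x)\le x^s\P(B\le x)^\ell\to0$ as $\ell\to\infty$, we have $\sum_\ell\cK^\ell\Psi=V$. For each $\epsilon>0$ there is a $C$ with $|F-w'\Psi|\le\epsilon\Psi+C\mathbf 1_{[0,C]}$. Furthermore,
\[
\sum_{\ell\ge0}\cK^\ell\mathbf 1_{[0,C]}(x)\le\sum_{\ell\ge0}\P(x-C\le A_1+\dots+A_\ell\le x)\le\frac{C+1}{\P(A\ge1)},
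\]
because $A$ is a non-negative integer. Here $\P(A\ge1)>0$ since $p>0$. Applying $\sum_\ell\cK^\ell$ to the bound on $|F-w'\Psi|$ and letting $\epsilon\to0$ completes the proof.
\end{proof}

\begin{proposition}\label{pro:counts}
Let $\lambda=(\sigma c_*)^{1/\gamma}$. For each graph $H$ on $[k]$,
\[
\lim_{x\to\infty}\sigma x^{-s_k}\,\E[\emb(H,\mS);\,L\le\lambda x]=v_H .
\]
\end{proposition}

\begin{proof}
Put $U_H(x)=\E[\emb(H,\mS);L\le x]$ and $w_H=\sigma^{-2k}c_*^{1-2k}v_H$. The claim is equivalent to $x^{-s_k}U_H(x)\to w_H$, which we prove by induction on $k$.

Define $F_H$ like $U_H$, but count only the embeddings whose image is not contained in a single $\mS^i$. Each embedding determines a deepest frame that generates its entire image. Decomposing according to the depth $\ell$ of this frame, the branching property and \eqref{eq:step} give
\[
U_H=\sum_{\ell\ge0}\cK^\ell F_H.
\]
For $k=1$ we have $F_H(x)=\E[\zeta;L\le x]\to\E[\zeta]$, and Lemma~\ref{le:green} yields the claim.

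Let $k\ge2$. An embedding counted by $F_H$ sends $r\ge0$ disjoint non-empty proper subsets $I_1,\dots,I_r$ of $[k]$ into distinct graphs $\mS^i$, and the remaining vertices to green vertices of $\mF$. Since $L\ge\max_iL_i$, the contribution of fixed sets $I_1,\dots,I_r$, given $\mF$, is at most
\begin{align}\label{eq:dom}
(\xi+\zeta)^k\prod_{j=1}^rU_{H[I_j]}(x).
\end{align}
In particular, $F_H$ is locally bounded. By induction the product is $O(x^{(2k'-r)\gamma})$ with $k'=\sum_j|I_j|$. This is $O(x^{(2k-3)\gamma})$ unless $r=2$ and $k'=k$.

It remains to treat a partition $\{I,I'\}$ of $[k]$, with $I$ sent into $\mS^i$ and $I'$ into $\mS^j$. Note that $s_{|I|}+s_{|I'|}=s_k-\gamma$. Given $\mF$, the sum $\Xi=\zeta+\sum_{l\ne i,j}L_l$ is finite and independent of $(\mS^i,\mS^j)$.

If $i$ and $j$ are adjacent, then $H$ must contain all edges between $I$ and $I'$, and $L_i+L_j\le L\le L_i+L_j+\Xi$. The contribution therefore lies between $\E[U(x-\Xi)\mid\mF]$ and $U(x)$, where $U$ vanishes for negative arguments and
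\[
U(x)=\int_{[0,x]}U_{H[I]}(x-y)\dd U_{H[I']}(y)=\big(\beta_{|I|,|I'|}\,w_{H[I]}w_{H[I']}+o(1)\big)x^{s_k-\gamma}.
\]
The last equality follows from the induction hypothesis by rescaling to $[0,1]$ and evaluating a beta integral. By dominated convergence, both bounds have these asymptotics.

If $i$ and $j$ are not adjacent, then $H$ must contain no edge between $I$ and $I'$, and $\max(L_i,L_j)\le L\le\max(L_i,L_j)+\Xi$. The same argument applies with $U=U_{H[I]}U_{H[I']}$, and the factor $\beta_{|I|,|I'|}$ is absent.

The expected numbers of adjacent and non-adjacent ordered pairs $(i,j)$ are $2pb$ and $2(1-p)b$. Averaging over $\mF$, with \eqref{eq:dom} as dominating bound, we obtain
\[
x^{\gamma-s_k}F_H(x)\to2b\sum_{\{I,I'\}}\chi_H(I,I')\,w_{H[I]}w_{H[I']}.
\]
Lemma~\ref{le:green} and \eqref{eq:vH} complete the induction.
\end{proof}

\section{Conditioning on the number of vertices}\label{sec:cond}

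\subsection{Moment bounds}

\begin{lemma}\label{le:moments}
For each integer $r\ge1$ we have $\E[\omega(\mS_n)^r]=O(n^{\alpha r})$.
\end{lemma}

\begin{proof}
Let $n\ge2$, $z=1-1/n$ and $m_r=\E[L^rz^{|\mS|}]$. This is finite, since $L\le|\mS|$. We first show by induction that
\begin{align}\label{eq:mr}
m_r=O(n^{\alpha r-1/2}).
\end{align}
We will use that $1-\Theta(z)\asymp n^{-1/2}$ by \eqref{eq:Theta}, and that for every function $g\ge0$
\begin{align}\label{eq:tilt}
\E\Big[z^{|\mS|}\sum_{i\le\xi}g(L_i)\Big]=\Theta(z)\,\E[z^{|\mS|}g(L)].
\end{align}

Let $x=n^\alpha$. From $L\le\zeta+\sum_iL_i$ we get
\[
(L-x)_+\le\sum_i(L_i-x)_++\Big(\zeta+\sum_i\min(L_i,x)-x\Big)_+.
\]
Numbers $y_i\in[0,x]$ satisfy $(\sum_iy_i-x)_+\le x^{-1}\sum_{i<j}y_iy_j$, by Bonferroni's inequality for independent events of probabilities $y_i/x$. We apply this with $\zeta$ counted as a sum of ones. As $\E[\min(L,x)]=O(x^{1-\gamma})=O(n^{\alpha-1/2})$, the last term in the display has mean $O(x^{1-2\gamma})=O(n^{\alpha-1})$. Now \eqref{eq:tilt} gives $(1-\Theta(z))\E[z^{|\mS|}(L-x)_+]=O(n^{\alpha-1})$. This proves \eqref{eq:mr} for $r=1$.

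For $r\ge2$ expand $(\zeta+\sum_iL_i)^r$. The terms $L_i^r$ contribute $\Theta(z)m_r$ to the resulting bound on $m_r$. Any other term involves $d\ge0$ distinct factors $L_i$, with exponents less than $r$ that sum to some $r'\le r$. By induction, such terms contribute $O(n^{\alpha r'-d/2})$. Either $d\ge2$, or $d=1$ and $r'\le r-1$, or $d=r'=0$. Since $\alpha>1/2$, the contribution is $O(n^{\alpha r-1})$ in each case. Hence \eqref{eq:mr} holds.

It follows that $\E[L^r;|\mS|\le n]=O(n^{\alpha r-1/2})$. The variables $B$ and $B_0$ are bounded by $\zeta+\sum_jL_j$ for a biased frame having moments of all orders. Therefore
\begin{align}\label{eq:Bmom}
\E[B^r;J\le n]+\E[B_0^r;J_0\le n]=O(n^{\alpha r-1/2}),\qquad r\ge1.
\end{align}
By \eqref{eq:spinebound}, \eqref{eq:spine} and \eqref{eq:qn},
\[
\E[\omega(\mS_n)^r]=O(n^{1/2})\sum_{\ell\ge0}\E\big[(B_0+\dots+B_\ell)^r;\ J_0+\dots+J_\ell=n\big].
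\]
Expand the power, and sum over $\ell$ and over the positions of the $d$ segments that occur in a monomial. This leaves a bounded number of terms
\[
O(n^{1/2})\,\E\big[B_0^{r_0}B_1^{r_1}\cdots B_d^{r_d}\,u^{*(d+1)}(n-J_0-\dots-J_d)\big],
\]
with $r_0\ge0$, $r_1,\dots,r_d\ge1$ and $\sum_ir_i=r$. Here $u^{*(d+1)}$ is the convolution power of the sequence in \eqref{eq:un}, and it vanishes for negative arguments. On $[0,n]$ it is $O(1)$ for $d=0$, and $O(n^{(d-1)/2})$ for $d\ge1$. By independence and \eqref{eq:Bmom}, each term is $O(n^{\alpha r})$.
\end{proof}

\subsection{A coupling for nearby sizes}

\begin{lemma}\label{le:coupling}
Suppose that $n\to\infty$ and $n'/n\to1$. Then $\mS_n$ and $\mS_{n'}$ may be coupled such that $(\omega(\mS_n)-\omega(\mS_{n'}))/n^\alpha\to0$ and $\tind(H,\mS_n)-\tind(H,\mS_{n'})\to0$ in probability, for every $H$.
\end{lemma}

\begin{proof}
Choose integers $\ell\to\infty$ with $|n'-n|=o(\ell^2)$ and $\ell^2=o(n)$. By \eqref{eq:qn} and the local limit theorem of \citet[\S50]{GK}, the sum $J_1+\dots+J_\ell$ obeys a local limit theorem on the scale $\ell^2$, with a continuous $1/2$-stable density. Hence $|\mT_\ell|/n\to0$ in probability, and by Scheff\'e's lemma
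\begin{align}\label{eq:tv}
d_{\mathrm{TV}}(n-|\mT_\ell|,\ n'-|\mT_\ell|)\to0.
\end{align}
The tail bound on $B$ in Lemma~\ref{le:segment} makes $(B_0+\dots+B_\ell)/\ell^{1/\gamma}$ tight. Since $\ell^{1/\gamma}=\ell^{2\alpha}=o(n^\alpha)$, we get $\omega(\mT_\ell)/n^\alpha\to0$ in probability.

Mark a uniform vertex of $\mS_n$. If its depth is at least $\ell$, call the graph formed by the tip and the first $\ell$ segments the \emph{inner graph}. The remaining segments form the \emph{outer graph}, into whose marked vertex the inner graph is substituted. By \eqref{eq:spine}, the inner graph exists and equals a given $T$ with probability
\[
\P(\mT_\ell=T)\,\frac{\E[\zeta]\,u_{n-|T|}}{nq_n}.
\]
Given this event, the law of the outer graph depends only on $n-|T|$. By \eqref{eq:un} the fraction tends to $1$ whenever $|T|=o(n)$. So the inner graph exists with high probability, and its total variation distance from $\mT_\ell$ tends to zero.

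The same holds for $n'$. By \eqref{eq:tv}, we may couple the two outer graphs so that they agree with high probability. Then $\mS_n$ and $\mS_{n'}$ differ only in their inner graphs. In probability, these have $o(n)$ vertices and clique number $o(n^\alpha)$.
\end{proof}

\subsection{Identifying the limit}

\begin{proposition}\label{pro:limit}
Let $\lambda=(\sigma c_*)^{1/\gamma}$. There is a constant $\lambda_p>0$ depending only on $p$ such that
\[
\big(\mS_n,\ \omega(\mS_n)/(\lambda n^\alpha)\big)\convd(W_p,\ X_p/\lambda_p).
\]
Moreover, for each graph $H$ on $[k]$,
\begin{align}\label{eq:joint}
\E\big[\tind(H,W_p)\,(X_p/\lambda_p)^{-s_k}\big]=\sqrt{\pi/2}\,(2k-1)\,v_H .
\end{align}
\end{proposition}

\begin{proof}
For a graph $H$ on $[k]$ and $x>0$ define a measure on $[0,\infty)$ by
\[
\nu_{H,x}=\sigma x^{-s_k}\sum_nq_n\,\E[\emb(H,\mS_n);\,\omega(\mS_n)\le\lambda x]\ \delta_{n/x^{2\gamma}}.
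\]
Its $j$th moment equals $\sigma x^{-s_{k+j}}\E[\emb(H,\mS)|\mS|^j;L\le\lambda x]$. By \eqref{eq:emb}, Proposition~\ref{pro:counts} and induction on $j$, this converges as $x\to\infty$ to $\sum_{H'}v_{H'}$. The sum is over the graphs on $[k+j]$ extending $H$, and by \eqref{eq:akbound} it is at most $2^{k+j}(k+j)!$. The method of moments shows that $\nu_{H,x}$ converges weakly to a measure $\nu_H$ of mass $v_H$, which depends only on $H$ and $p$. Since $q_n\emb(H,\mS_n)=O(n^{k-3/2})$, the measure $\nu_H$ is absolutely continuous on $[0,\infty)$.

Put $Y_n=\omega(\mS_n)/(\lambda n^\alpha)$. By Lemma~\ref{le:moments} the sequence $(\mS_n,Y_n)$ is tight. Let $(W,Y)$ be its limit along a subsequence $(n_i)$. Lemma~\ref{le:coupling} and a diagonal argument show that the Prokhorov distance between $(\mS_n,Y_n)$ and $(W,Y)$ tends to zero, uniformly over $n\in[n_i,(1+\epsilon)n_i]$, when first $i\to\infty$ and then $\epsilon\to0$.

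Fix $y>0$ with $\P(Y=y)=0$, and put $m=y^{-2\gamma}$ and $x=yn_i^\alpha$. The atoms of $\nu_{H,x}$ in $[m,(1+\epsilon)m]$ correspond to the integers $n\in[n_i,(1+\epsilon)n_i]$. The condition $\omega(\mS_n)\le\lambda x$ reads $Y_n\le y(n_i/n)^\alpha$. Using \eqref{eq:emb} and \eqref{eq:qn}, we obtain
\[
\lim_{\epsilon\to0}\frac{\nu_H([m,(1+\epsilon)m])}{\epsilon m}=\frac{m^{k-3/2}}{\sqrt{2\pi}}\,\E[\tind(H,W);\,Y\le m^{-\alpha}].
\]
This holds for all but countably many $m$, so the right-hand side is a density of $\nu_H$. Hence $\nu_H$ determines $\E[\tind(H,W);Y\le y]$ for almost all $y$, and by right-continuity for all $y\ge0$. As the functions $\tind(H,\cdot)$ span a dense subspace, the law of $(W,Y)$ is determined. It depends only on $p$, and neither on the subsequence nor otherwise on the law of $\mF$. Integrating the density gives
\[
v_H=\frac{\E[\tind(H,W)Y^{-s_k}]}{\sqrt{2\pi}\,(k-1/2)}.
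\]

It remains to compute the limit for one frame. Let $\mF$ be a single green vertex with probability $1/2$, two adjacent blue vertices with probability $p/2$, and two non-adjacent blue vertices with probability $(1-p)/2$. This frame satisfies \eqref{eq:ass} and \eqref{eq:aper} with parameter $p$. By Section~\ref{sec:limit}, $\mS_n$ is then distributed like $G(n,W_p)$ up to isomorphism. Let $\lambda_p$ be the value of $\lambda$ for this frame. Theorem~\ref{te:abbds} shows that $(W,Y)$ is distributed like $(W_p,X_p/\lambda_p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:general}]
The complement of $\mF$ satisfies our assumptions with parameter $1-p$, and it generates $\overline\mS$. Apply Proposition~\ref{pro:limit} to both frames. Any subsequential limit $(W,Y,\overline Y)$ of the triple then has $W$ distributed like $W_p$. Moreover, $Y=c\,x_p(W)$ and $\overline Y=\bar c\,x_{1-p}(1-W)$ almost surely, where $c=\lambda/\lambda_p$ and $\bar c$ is the corresponding constant for the complement. This determines the joint law. The moments converge by Lemma~\ref{le:moments}.
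\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:law}]
Summing \eqref{eq:joint} over the graphs $H$ on $[k]$ gives the moment formula. Put $V=(X_p/\lambda_p)^{-2\gamma}$. By \eqref{eq:akbound}, the finite measure $\E[V^{1/2};V\in\cdot\,]$ has an exponential moment. It is therefore determined by its moments $\E[V^{k-1/2}]$, $k\ge1$, and it determines the law of $V$.

As $\kappa(s_k)=O(k)$, there is a $C$ with $a_k\ge a_ia_j/(Ck)$ for $k\ge2$, $i=\lfloor k/2\rfloor$ and $j=\lceil k/2\rceil$. Since $ij\ge k^2/9$, the numbers $a_k'=a_k/(9Ck)$ satisfy $a_k'\ge a_i'a_j'$, and so $a_k'\ge(a_1')^k$. Together with \eqref{eq:akbound} this yields
\[
\E[V^{k-1/2}]^{1/(k-1/2)}\asymp k.
\]
Markov's inequality now gives $\P(V\ge y)\le e^{-c_1y}$ for large $y$. The Paley--Zygmund inequality for $V^{k-1/2}$ gives $\P(V\ge c_2k)\ge e^{-c_3k}$ for all $k\ge1$. Here $c_1,c_2,c_3$ are positive constants. This proves the lower tail estimate for $X_p$. Finally, $\alpha(p)$ determines $p$ by \eqref{eq:gamma}.
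\end{proof}

\section{Applying the limit theorem to random cographs and other classes}

\begin{proof}[Proof of Theorem~\ref{te:classes}]
The \emph{Boltzmann law} on $\cN^\pm$ gives a member of size $n$ the probability $\rho^n/\cN(\rho)$, with an additional factor $1/n!$ in the labelled case. We define random frames $\mF^\pm$. With probability $\rho/\cN(\rho)$, the frame $\mF^\pm$ is a single green vertex. The remaining probability is distributed as follows.
\begin{enumerate}
\item For labelled graphs, each member of $\cR^\pm$ on $[k]$ has probability $\cN(\rho)^{k-1}/k!$. For permutations, each member of size $k$ has probability $\cN(\rho)^{k-1}$. All vertices are blue.
\item For unlabelled graphs we draw a member of $\cR^\pm$ on $[k]$ together with an automorphism. A pair whose automorphism has $n_i$ cycles of length $i$ has probability $\prod_i\cN(\rho^i)^{n_i}/(k!\,\cN(\rho))$. The fixed points are blue. For each cycle of length $i\ge2$ we independently draw an unlabelled $G\in\cN^\mp$ with probability $\rho^{i|G|}/\cN(\rho^i)$, and substitute a green copy of $G$ into every vertex of the cycle.
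\end{enumerate}
By \eqref{eq:spec}, substituting independent Boltzmann members of $\cN^\mp$ into the blue vertices of $\mF^\pm$ produces a Boltzmann member of $\cN^\pm$. In case (2) this is the P\'olya--Boltzmann sampler of \citet[Thm.~4.2]{BFKV}, and it amounts to Burnside's lemma.

The numbers $\xi^\pm,\zeta^\pm$ of blue and green vertices of $\mF^\pm$ satisfy
\[
\E[y^{\xi^\pm}z^{\zeta^\pm}]=E(\rho z,\cN(\rho)y)/\cN(\rho).
\]
They have finite exponential moments by subcriticality, and $\E[\xi^\pm]=1$ by \eqref{eq:crit}. Let $\mF$ be the result of substituting independent copies of $\mF^-$ into the blue vertices of $\mF^+$. Then $\E[\xi]=1$, and $\xi+\zeta$ has a finite exponential moment. Two blue vertices of $\mF$ lie either in different copies of $\mF^-$ or in the same one. Writing $\eta^\pm$ for the number of edges of $\mF^\pm$ with two blue ends, we get
\begin{align}\label{eq:p}
p=\frac{\E[\eta^+]+\E[\eta^-]}{2\,\E\big[\binom{\xi^+}2\big]}.
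\end{align}
With positive probability $\mF^+$ is an edge between two blue vertices, and with positive probability $\mF^-$ consists of two non-adjacent blue vertices. Hence $0<p<1$.

The tree of frames is almost surely finite. Iterating the substitution property therefore shows that $\mS$ follows the Boltzmann law on $\cN^+$. In particular, \eqref{eq:aper} holds and $\mS_n$ is uniform among the members of $\cN^+$ of size $n$. Theorem~\ref{te:general} proves the claim for $\cN^+$. Exchanging the signs proves it for $\cN^-$, with the same value \eqref{eq:p} of $p$.

We now pass to $\cC$. Each member splits uniquely into components from $\cN^+$, which for permutations are the blocks of the skew sum. Thus $1+\cC(z)$ equals $\exp(\cN(z))$, $\exp(\sum_i\cN(z^i)/i)$ or $1/(1-\cN(z))$, for labelled graphs, unlabelled graphs and permutations respectively. Put $\cM=1+\cC$ for graphs and $\cM=(1+\cC)^2$ for permutations. Recall that $\rho<1$ for unlabelled graphs, and note that $\cN(\rho)<1$ for permutations. The singular expansion of $\cN(\rho z)=\cN(\rho)\cS(z)$ then gives $[z^n]\cC(z)\sim\cM(\rho)[z^n]\cN(z)$. For fixed $j$ and $n>2j$, the probability that $\mC_n$ has a component of size $n-j$ equals
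\[
\frac{[z^j]\cM(z)\cdot[z^{n-j}]\cN(z)}{[z^n]\cC(z)}\longrightarrow\frac{\rho^j[z^j]\cM(z)}{\cM(\rho)}.
\]
These limits sum to one. So the number of vertices outside the largest component is tight. Given that this component has size $n-j>n/2$, it is uniform among the members of $\cN^+$ of that size. Hence the convergence in distribution carries over to $\mC_n$.

Finally, $\cC=\cN^+\cup\cN^-$. Each moment of $\omega(\mC_n)$ or $\omega(\overline\mC_n)$ is thus at most the sum of the corresponding moments for $\cN^+$ and $\cN^-$. This gives uniform integrability, and the moments converge.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{te:main}]
The three classes correspond to $\cP=\emptyset$ and are hence subcritical. The blue vertices of $\mF^+$ form a clique, and those of $\mF^-$ form an independent set. So \eqref{eq:p} gives $p=1/2$, and Theorem~\ref{te:classes} applies. Each of the three random graphs is distributed like its complement up to isomorphism; for permutations this follows by reversal. Since $X_{1/2}$ and $\overline X_{1/2}$ have the same law on $(0,\infty)$, we conclude that $\bar c=c$.
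\end{proof}

\end{document}
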